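\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\Opt}{{\sf Opt}}
\newcommand{\capa}{{\sf cap}}
\newcommand{\Sep}{{\sf Sep}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
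\newcommand{\cR}{\mathcal{R}}

\title{Optimal online matching on trees and on products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online metric matching, servers are placed on $m$ sites of a metric space. Requests arrive one at a time, and each of them must be given an unused server immediately, at a cost equal to their distance. We prove that on tree metrics the best competitive ratio of a randomized algorithm is $\Theta(\log m)$, whatever the degrees, the edge lengths and the number of servers per site. To our knowledge, the best published bound for arbitrary trees was the squared logarithmic bound of Bansal, Buchbinder, Gupta and Naor, which holds in every metric space. The main step is a random hierarchical decomposition of a tree, with logarithmic stretch, in which every block can be searched for a free server at a cost proportional to its scale. The logarithmic bound extends to products of a bounded number of trees, and therefore to $k$-outerplanar graphs, to graphs of bounded pathwidth and to hyperbolic groups.
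\end{abstract}

\section{Introduction}

\subsection{Foreword}

Online metric matching was introduced by Kalyanasundaram and Pruhs \cite{KP} and by Khuller, Mitchell and Vazirani \cite{KMV}. With $n$ servers, the optimal deterministic competitive ratio is $2n-1$. For randomized algorithms, a star gives the lower bound $\Omega(\log n)$ \cite{MNP}, and Bansal, Buchbinder, Gupta and Naor \cite{BBGN} proved the upper bound $O(\log^2 n)$. Whether one logarithm suffices is a long-standing question.

The two logarithms of \cite{BBGN} have different origins. The first is paid to replace the space by a random hierarchy of blocks, and this replacement already loses a logarithm on a path. The second is paid each time a request has to look for a free server in a block, and this search already loses a logarithm on a star. A ratio $O(\log n)$ is known when only one of these phenomena is present: on hierarchically separated trees \cite{BBGN}, and on the line and other doubling spaces \cite{GL,Rag18}. A general tree has long paths and large stars at all scales, so neither argument applies to it.

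We answer the question for all trees (Theorem \ref{thm:tree}): the two logarithms can be added instead of multiplied. To do so, we cut the tree more often than the usual hierarchies do, until every block is cheap to search. The additional cuts are placed below the branchings, and we show that they leave the stretch logarithmic (Theorem \ref{thm:decomposition}). We then treat products of trees (Theorem \ref{thm:product}). We do not settle the question for arbitrary metric spaces.

\subsection{Definition of the model}

Throughout, $(X,d)$ is a metric space and $S\subseteq X$ is a set of $m\geq 2$ \emph{sites}. The site $s$ carries $\capa(s)\geq 1$ servers, and we write $\capa(B)=\sum_{s\in B}\capa(s)$ for $B\subseteq S$. These data are known in advance.

\paragraph{Arrival of the requests.} Requests $r_1,\ldots,r_n\in X$, with $n\leq \capa(S)$, are revealed in this order. When $r_t$ is revealed, the algorithm assigns it irrevocably to a site $s_t$. The assignment has to be \emph{feasible}: no site $s$ receives more than $\capa(s)$ requests. The classical matching problem is the case $n=\capa(S)$, in which $m\leq n$. The general case is also called online transportation.

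\paragraph{Cost.} The algorithm pays $\sum_t d(r_t,s_t)$. We denote by $\Opt$ the minimum of this sum over all feasible assignments. A randomized algorithm is \emph{$\alpha$-competitive} if its expected cost is at most $\alpha\,\Opt$ for every sequence of requests. As usual, this sequence does not depend on the random choices of the algorithm.

\paragraph{Some notation.} A \emph{tree} is finite, has positive edge lengths, and is equipped with its path metric. For a partition $\cP$, we set $\Sep_{\cP}(x,y)=1$ if $x$ and $y$ are in different blocks of $\cP$, and $\Sep_\cP(x,y)=0$ otherwise. For two probability measures $\nu,\nu'$ on a finite metric space, $W(\nu,\nu')$ is the minimum of $\E\, d(Y,Y')$ over all couplings of $Y\sim\nu$ and $Y'\sim\nu'$.

\subsection{Model and main results on trees}

We say that $S$ is a \emph{tree metric} if it is isometric to a set of vertices of some tree. Nothing is assumed about the rest of $X$. Our main result is the following.

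\begin{theorem}\label{thm:tree}
There is a universal constant $c$ such that, whenever $S$ is a tree metric, there is a randomized algorithm which is $c\log m$-competitive.
\end{theorem}

The order $\log m$ cannot be improved. This is well known (see \cite{MNP}), and we recall the argument in Section \ref{sec:lower}.

\begin{proposition}\label{prop:lower}
On the star with $m$ edges of length $1$ and one server on each leaf, no randomized algorithm has a competitive ratio smaller than $2\sum_{i=1}^m 1/i-1$.
\end{proposition}

Theorem \ref{thm:tree} is a consequence of three results, organized around the next definition. It measures the cost of staying on an available site while the sites of a block become unavailable in an unknown order.

\begin{definition}\label{def:search}
A finite metric space $C$ is \emph{$L$-searchable} if $\diam C\leq L$ and if one can associate with each non-empty $A\subseteq C$ a probability measure $\nu_A$ on $A$, in such a way that
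\[
\sum_{i=1}^{t}W(\nu_{A_{i-1}},\nu_{A_i})\leq L
\qquad\text{for every chain } C\supseteq A_0\supseteq A_1\supseteq\cdots\supseteq A_t\neq\emptyset .
\]
\end{definition}

A non-empty subset of an $L$-searchable space is again $L$-searchable.

The first result reduces the matching problem to searches inside blocks. It is proved in Section \ref{sec:reduction}.

\begin{theorem}[From searches to matchings]\label{thm:reduction}
Let $(\cP_j)_{j_0\leq j\leq j_1}$ be partitions of $S$ such that $\cP_j$ refines $\cP_{j+1}$, the blocks of $\cP_{j_0}$ are singletons and $\cP_{j_1}=\{S\}$. Assume that every block of $\cP_j$ is $\kappa 2^j$-searchable. Then there is a randomized algorithm such that, for all requests $r_1,\ldots,r_n\in S$ and every feasible assignment $(s^*_t)$,
\[
\E\sum_t d(r_t,s_t)\leq 4\kappa\sum_t\sum_{j=j_0}^{j_1} 2^j\,\Sep_{\cP_j}(r_t,s^*_t).
\]
\end{theorem}

The second one bounds the cost of a search in terms of covering numbers. It is proved in Section \ref{sec:entropy}.

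\begin{theorem}[From coverings to searches]\label{thm:entropy}
Let $\delta_0,\ldots,\delta_K>0$, $\delta_{K+1}=0$ and $b_1,\ldots,b_{K+1}\geq 1$. Let $C$ be a finite metric space with $\diam C\leq\delta_0$. Assume that, for $1\leq k\leq K+1$, the space $C$ is covered by at most $e^{b_k}$ sets of diameter at most $\delta_k$. Then $C$ is $L$-searchable, with
\[
L=\Bigg(\sum_{k=0}^{K}\sqrt{\delta_k\, b_{k+1}}\Bigg)^{2}.
\]
\end{theorem}

The third one is the heart of the paper. It is proved in Sections \ref{sec:construction} to \ref{sec:stretch}.

\begin{theorem}[Block decomposition of a tree]\label{thm:decomposition}
Let $T$ be a tree with $N$ vertices and metric $d_T$, and let $I\geq1$ be an integer such that $\lambda:=2^I>\log_2N$. Set
\begin{equation}\label{eq:ak}
a_k=2^{k-I}+k/2+3 .
\end{equation}
There are random partitions $(\cQ_j)_{j\in\Z}$ of the vertex set of $T$ with the following properties.
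\begin{enumerate}[$(i)$]
\item\label{it:cover} Every block of $\cQ_j$ has diameter at most $4\cdot2^j$. For $1\leq k\leq 2I$, it is covered by at most $2^{a_k}$ sets of diameter at most $5\cdot 2^{j-k/2}$.
\item\label{it:stretch} For all vertices $x$ and $y$,
\[
\sum_{j\in\Z}2^j\,\E\,\Sep_{\cQ_j}(x,y)\leq 16\,\lambda\, d_T(x,y).
\]
\item\label{it:finite} There are $j_0<j_1$, depending only on $T$ and $I$, such that $\cQ_j$ consists of singletons for $j\leq j_0$ and has a single block for $j\geq j_1$.
\end{enumerate}
\end{theorem}

\begin{remark}
With the bound on the diameter alone, such partitions exist in every finite metric space \cite{FRT}, up to the values of the constants. The new point is the bound on the covering numbers. Together with Theorem \ref{thm:entropy}, it shows that every block of $\cQ_j$ is $O(2^j)$-searchable, with a constant that does not depend on $N$ (see Lemma \ref{lem:blocks}).
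\end{remark}

\subsection{Model and main results on products of trees}

Let $q\geq1$ be an integer and let $D\geq1$. A \emph{$(q,D)$-embedding} of $S$ consists of random trees $T_1,\ldots,T_q$ and random maps $\varphi_l:S\to T_l$ such that the function
\[
d_\varphi(x,y)=\sum_{l=1}^q d_{T_l}\big(\varphi_l(x),\varphi_l(y)\big)
\]
satisfies $d_\varphi\geq d$ almost surely, and $\E\, d_\varphi(x,y)\leq D\,d(x,y)$ for all $x,y\in S$.

\begin{theorem}\label{thm:product}
If $S$ has a $(q,D)$-embedding, then there is a randomized algorithm with competitive ratio at most $2\cdot10^6\,D\,q^2\log_2(2m)$.
\end{theorem}

Theorem \ref{thm:tree} is the case $q=D=1$. We have made no attempt to optimize the constant. Theorem \ref{thm:product} and the next corollary are proved in Section \ref{sec:conclusion}.

\begin{corollary}\label{cor:classes}
There is an $O(\log m)$-competitive randomized algorithm in each of the following cases.
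\begin{enumerate}[$(i)$]
\item $X$ is an edge-weighted graph which is $k$-outerplanar or has pathwidth at most $k$. The constant depends only on $k$.
\item $X$ is a Gromov hyperbolic group with a word metric. The constant depends only on the group and on its finite generating set.
\end{enumerate}
\end{corollary}

\subsection{Related models}

\subsubsection{Open questions}

Our construction uses the fact that the size of the subtree below a vertex decreases along a path that leaves the root, so that it can be halved at most $\log_2N$ times. We have no substitute for this in a series-parallel graph, where a single geodesic may enter and leave many small pieces.

\begin{question}
Is there an $O(\log m)$-competitive algorithm on series-parallel graphs? On planar graphs? In every metric space?
\end{question}

One may also ask for the correct dependence on $q$ in Theorem \ref{thm:product}.

\subsubsection{Related results in the literature}

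\paragraph{Adversarial requests.} Meyerson, Nanavati and Poplawski \cite{MNP} obtained the ratio $O(\log^3n)$ in general metric spaces. The closest works to ours are \cite{BBGN} and \cite{GL}. Bansal, Buchbinder, Gupta and Naor \cite{BBGN} give an $O(\log n)$-competitive algorithm on $2$-hierarchically separated trees, and combine it with the embedding of \cite{FRT}. Gupta and Lewi \cite{GL} obtain $O(\log n)$ in doubling spaces, by exploiting the bounded degrees of the hierarchy. On the line, Raghvendra \cite{Rag18} obtains $O(\log n)$ deterministically, and Peserico and Scquizzato \cite{PS} prove a lower bound $\Omega(\sqrt{\log n})$ for randomized algorithms.

\paragraph{Other models on trees.} When the requests are independent and have a known common distribution, Gupta, Guruganesh, Peng and Wajc \cite{GGPW} achieve a constant ratio on trees. Bender, Gilbert, Krishnan and Pruhs \cite{BGKP} study the search problem of a single car on a tree, for algorithms that can be implemented by posting prices. We do not consider this restriction.

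\paragraph{Origin of the tools.} The proof of Theorem \ref{thm:reduction} follows the scheme of \cite{BBGN}: requests are reassigned virtually, and those which have travelled less far in the hierarchy have priority. We allow an arbitrary search strategy inside each block. This is possible because the number of requests that overflow from a block does not depend on that strategy.

The strategy of Theorem \ref{thm:entropy} uses exponential weights at each node of a hierarchy, with a temperature that depends on the depth. Recursive strategies of this kind are classical for metrical task systems \cite{BBBT,CL}, and the sum over scales is a form of Dudley's chaining \cite{Dudley}.

In Theorem \ref{thm:decomposition}, cutting along randomly shifted levels of a height function is a standard device (see \cite{KPR}), and sorting vertices by the logarithm of their subtree size goes back to heavy path decompositions \cite{ST}. What we add is the choice of the height function.

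\subsection{Contents of the paper}

\textbf{Section \ref{sec:general} proves the two results that hold in every metric space}, namely Theorem \ref{thm:reduction} in Section \ref{sec:reduction} and Theorem \ref{thm:entropy} in Section \ref{sec:entropy}.

\textbf{Section \ref{sec:trees} deals with trees.} The blocks are built in Section \ref{sec:construction}. Their covering numbers are bounded in Section \ref{sec:cover}, and the separation probabilities in Section \ref{sec:stretch}. Section \ref{sec:conclusion} puts the pieces together, and Section \ref{sec:lower} gives the lower bound. The published results that we use are stated in Appendix \ref{app}.

\section{Matching and searching in blocks}\label{sec:general}

\subsection{Proof of Theorem \ref{thm:reduction}}\label{sec:reduction}

The algorithm simulates an auxiliary system of balls, one for each request. Unlike the requests, the balls may move several times. Between two arrivals, each site holds as many balls as it has received requests.

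\paragraph{Levels and priorities.} Each ball has a \emph{level} $j\geq j_0$, which can only increase. Its \emph{block} is the block of $\cP_j$ that contains its request. The $i$th ball to reach level $j$ carries the \emph{label} $(j,i)$ for as long as it stays at this level. Labels are ordered lexicographically, and a smaller label means a higher priority.

A site $s$ is \emph{closed} for a ball $b$ if it holds $\capa(s)$ balls whose labels are smaller than that of $b$. We let $A(b)$ be the set of sites of the block of $b$ which are not closed for $b$.

\paragraph{Guides.} For each $j$ and each block of $\cP_j$, fix a family $(\nu_A)$ as in Definition \ref{def:search}. When a ball $b$ receives a new label and $A(b)\neq\emptyset$, it also receives a \emph{guide}, which is a site drawn according to $\nu_{A(b)}$. Each time $A(b)$ changes from $A$ to a non-empty set $A'$, the guide is moved according to the transition kernel of a fixed optimal coupling of $\nu_A$ and $\nu_{A'}$. Thus the guide belongs to $A(b)$ as long as this set is non-empty. Each label has its own source of randomness for these choices, and the sources are independent. A move of the guide does not by itself move the ball.

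\paragraph{Arrival of a request.} When $r_t$ arrives, a ball of level $j_0$ is created at $r_t$. It is declared \emph{active}; an active ball is not counted as being held by any site. We then repeat the following step, where $b$ is the active ball.
\begin{itemize}
\item If $A(b)=\emptyset$, the level of $b$ increases by one, and $b$ stays active.
\item Otherwise, $b$ moves to the position $s$ of its guide, and is now held by $s$.
\begin{itemize}
\item If $s$ held fewer than $\capa(s)$ balls before this move, we stop and set $s_t=s$.
\item If not, the ball of $s$ with the largest label is evicted at the same instant, and becomes the active ball.
\end{itemize}
\end{itemize}

In the last case $s$ was not closed for $b$, so the evicted ball has a larger label than $b$. The label of the active ball therefore increases at every step that does not stop the procedure. Moreover, no ball leaves level $j_1$: this would require $\capa(S)$ other balls, whereas there are at most $n-1$. Hence the procedure stops. Its net effect on the numbers of balls is to add one at $s_t$, so the assignment $(s_t)$ is feasible.

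The moves made during the $t$th arrival form a path from $r_t$ to $s_t$. By the triangle inequality,
\begin{equation}\label{eq:travel}
\sum_t d(r_t,s_t)\leq\text{total distance travelled by the balls.}
\end{equation}
We bound the right-hand side label by label.

\begin{lemma}\label{lem:label}
For every label $(j,i)$, the expected distance travelled by a ball while it carries this label is at most $2\kappa2^j$. This distance is zero if $j=j_0$.
\end{lemma}

\begin{proof}
A ball always lies in its block, since it only moves to sites of that block and since its block grows with its level. This settles the case $j=j_0$.

Consider the number of balls held by a site $s$ whose labels are smaller than $(j,i)$. A ball changes its label only while it is active, and it leaves $s$ only when it is replaced by a ball with a smaller label. So this number never decreases. Consequently, while a ball $b$ carries the label $(j,i)$, the successive values of $A(b)$ form a decreasing chain.

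Next, a ball is evicted exactly when its site becomes closed for it. Its evictions, its moves and its change of level are therefore determined by the balls with smaller labels and by the source of randomness of its own label. By induction on the steps of the procedure, the evolution of the balls with labels smaller than $(j,i)$ is a function of the requests and of the sources of these labels. Let us condition on these sources. This determines whether the label $(j,i)$ is ever given, the block concerned, and the chain $A_0\supseteq A_1\supseteq\cdots$ of the non-empty values of $A(b)$.

The source of $(j,i)$ is independent of this information. Under the conditioning, consecutive positions of the guide are thus optimally coupled samples of $\nu_{A_0},\nu_{A_1},\ldots$, and the expected length of the trajectory of the guide is at most $\kappa2^j$.

The first move of $b$ with this label takes place inside its block, so it has length at most $\kappa2^j$. Each later move goes from the position that the guide had at the previous move to its current position. The total length of these later moves is at most the length of the trajectory of the guide.
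\end{proof}

\begin{lemma}\label{lem:overflow}
For $j_0\leq j<j_1$, the number of balls that reach level $j+1$ is at most $\sum_t\Sep_{\cP_j}(r_t,s^*_t)$, whatever the random choices.
\end{lemma}

\begin{proof}
Let $B\in\cP_j$. Let $R(B)$ be the number of requests in $B$, and let $E(B)$ be the number of their balls that reach level $j+1$. Assume that $E(B)\geq1$, and look at the moment when the last of these $E(B)$ balls leaves level $j$. All the sites of $B$ are closed for it, so they hold $\capa(B)$ balls of level at most $j$. Each of these lies in its own block, and thus comes from a request in $B$. None of them is among the $E(B)$ balls, because levels do not decrease. Hence $E(B)\leq R(B)-\capa(B)$.

On the other hand, the feasible assignment $(s^*_t)$ sends at least $R(B)-\capa(B)$ requests of $B$ outside $B$. We conclude by summing over $B$.
\end{proof}

\paragraph{Conclusion.} By \eqref{eq:travel} and Lemmas \ref{lem:label} and \ref{lem:overflow}, the expected cost is at most
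\[
\sum_{j=j_0}^{j_1-1}2\kappa2^{j+1}\sum_t\Sep_{\cP_j}(r_t,s^*_t),
\]
which proves Theorem \ref{thm:reduction}.\qed

\subsection{Proof of Theorem \ref{thm:entropy}}\label{sec:entropy}

We turn each covering into a partition and take successive common refinements. This gives partitions $\cR_0=\{C\},\cR_1,\ldots,\cR_{K+1}$, whose elements we call \emph{cells}. A cell of $\cR_k$ has diameter at most $\delta_k$. For $k\leq K$, it is the union of at most $e^{b_{k+1}}$ cells of $\cR_{k+1}$, its \emph{children}. The cells of $\cR_{K+1}$ are singletons. Cells of different partitions are regarded as distinct, even when they are equal as sets.

For $0\leq k\leq K$, set $\tau_k=\sqrt{\delta_k/b_{k+1}}$. Then
\begin{equation}\label{eq:temperatures}
\sum_{k=0}^K\tau_kb_{k+1}=\sum_{k=0}^K\frac{\delta_k}{\tau_k}=\sqrt L .
\end{equation}

\paragraph{The measures $\nu_A$.} Let $\theta\in[0,\infty]^C$ have at least one finite coordinate. We give a value $V(B)\in[0,\infty]$ to each cell. On $\cR_{K+1}$ we set $V(\{x\})=\theta_x$, and for $B\in\cR_k$ with $k\leq K$ we set
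\[
V(B)=-\tau_k\ln\Bigg(e^{-b_{k+1}}\sum_{B'\text{ child of }B}e^{-V(B')/\tau_k}\Bigg).
\]
The values are non-negative by induction, since the sum has at most $e^{b_{k+1}}$ terms. The value $V(B)$ is finite if and only if $B$ contains a point $x$ with $\theta_x<\infty$. For such a cell $B\in\cR_k$ with $k\leq K$, and for a child $B'$ of $B$, let
\[
p(B'\mid B)=\frac{e^{-V(B')/\tau_k}}{\sum_{B''\text{ child of }B}e^{-V(B'')/\tau_k}} .
\]
Starting from $C$ and descending with these probabilities, we reach a random point of $C$.

For a non-empty $A\subseteq C$, take $\theta=0$ on $A$ and $\theta=\infty$ outside $A$. We let $\nu_A$ be the law of the point reached, which is supported by $A$, and we let $\Phi(A)$ be the value of the cell $C$. We have $V(B)\leq V(B')+\tau_kb_{k+1}$ for each child $B'$ of a cell $B\in\cR_k$. Applying this along the cells that contain a given point of $A$, we obtain
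\begin{equation}\label{eq:range}
0\leq\Phi(A)\leq\sqrt L .
\end{equation}

\begin{claim}\label{claim:step}
If $x\in A$ and $A'=A\setminus\{x\}$ is not empty, then
\[
W(\nu_A,\nu_{A'})\leq\sqrt L\,\big(\Phi(A')-\Phi(A)\big).
\]
\end{claim}

The theorem follows from this claim. Indeed, by the triangle inequality for $W$, it is enough to consider chains in which one point is removed at each step. Along such a chain the right-hand sides telescope, and their sum is at most $L$ by \eqref{eq:range}. Finally, $\diam C\leq\delta_0\leq L$ since $b_1\geq1$.

\begin{proof}[Proof of Claim \ref{claim:step}]
We start from the vector $\theta$ associated with $A$, and let $\theta_x$ increase from $0$ to $\infty$. A dot denotes a derivative with respect to $\theta_x$.

Fix a $1$-Lipschitz function $f$ on $C$. For a cell $B$ that meets $A$, let $F(B)$ be the expectation of $f$ at the point reached by descending from $B$. Let $B_k$ be the cell of $\cR_k$ that contains $x$, and write
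\[
V_k=V(B_k),\qquad F_k=F(B_k),\qquad p_k=p(B_{k+1}\mid B_k).
\]
The quantities $V(B)$ and $F(B)$ do not depend on $\theta_x$ when $x\notin B$. Hence, for $k\leq K$,
\[
\dot V_k=p_k\dot V_{k+1}
\qquad\text{and}\qquad
\dot p(B'\mid B_k)=-\frac{\dot V_{k+1}}{\tau_k}\,p(B'\mid B_k)\big(\ind{B'=B_{k+1}}-p_k\big),
\]
while $\dot V_{K+1}=1$ and $\dot F_{K+1}=0$. We now differentiate $F_k=\sum_{B'}p(B'\mid B_k)F(B')$, where the sum is over the children of $B_k$ that meet $A$. This gives
\[
\dot F_k=p_k\dot F_{k+1}-\frac{\dot V_k}{\tau_k}\,(F_{k+1}-F_k).
\]
Both $F_k$ and $F_{k+1}$ are averages of $f$ over points of $B_k$, so $|F_{k+1}-F_k|\leq\delta_k$. A downward induction on $k$ then yields
\[
|\dot F_k|\leq\dot V_k\sum_{l=k}^K\frac{\delta_l}{\tau_l},
\qquad\text{and in particular}\qquad |\dot F_0|\leq\sqrt L\,\dot V_0
\]
by \eqref{eq:temperatures}.

When $\theta_x\to\infty$, the values $V(B)$ and $F(B)$ of a cell that meets $A'$ converge to those associated with $A'$. This follows by induction from the singletons upwards: a child that does not meet $A'$ is chosen with a probability that tends to $0$, and $f$ is bounded. Integrating over $\theta_x\in[0,\infty)$, we get
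\[
\Big|\int f\,d\nu_{A'}-\int f\,d\nu_A\Big|\leq\sqrt L\,\big(\Phi(A')-\Phi(A)\big).
\]
Taking the supremum over $f$ proves the claim, by Theorem \ref{thm:KR}.
\end{proof}

\section{Matching on trees}\label{sec:trees}

\subsection{Construction of the blocks}\label{sec:construction}

In Sections \ref{sec:construction} to \ref{sec:stretch}, we fix $T$, $N$, $I$ and $\lambda=2^I$ as in Theorem \ref{thm:decomposition}, and we root $T$ at an arbitrary vertex. An edge is written $e=(u,v)$ with $u$ the parent of $v$, and $\ell(e)$ is its length. We view $e$ as a segment of length $\ell(e)$, equipped with the Lebesgue measure $\Leb$. A \emph{downward path} is a path that moves away from the root.

\paragraph{Idea of the construction.} A block of scale $\Delta$ is expensive to search if it contains many long branches. We therefore mark the edges where the size of the subtree drops, and we forbid a block that contains a marked edge to extend far below it. It would be too costly to cut independently below each mark, since a point may have marks above it at many different distances. Instead, a point can be cut only at the scales that are comparable to its distance to the \emph{last} mark above it. A downward path carries few marks, so the points that are exempted by this rule have a small total length, and there is still enough room to cut.

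\paragraph{Marks.} Let $n(v)$ be the number of descendants of $v$, including $v$ itself, and let
\[
g(v)=\log_2\big(N/n(v)\big)\in[0,\lambda).
\]
For $1\leq i\leq I$, set
\[
h_i=2^{-i}\lambda\qquad\text{and}\qquad c_i(v)=\lfloor g(v)/h_i\rfloor\in\{0,\ldots,2^i-1\}.
\]
An edge $(u,v)$ is \emph{$i$-marked} if $c_i(u)\neq c_i(v)$. The function $c_i$ is non-decreasing along downward paths, and so
\begin{equation}\label{eq:fewmarks}
\text{a downward path contains fewer than $2^i$ edges that are $i$-marked.}
\end{equation}
Let $p$ be an interior point of an edge $e$. Consider the edges from the root down to $e$, with $e$ included. If $(u,v)$ is the last $i$-marked edge among them, we set $\gamma_i(p)=d_T(u,p)$. If there is none, we set $\gamma_i(p)=\infty$. These definitions do not involve the scale.

\paragraph{Weights.} We now fix $j\in\Z$ and write $\Delta=2^j$. For $1\leq i\leq I$, let
\[
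\rho_{i,j}=\frac{2^{i/2}}{\lambda}\,\Delta
\qquad\text{and}\qquad
Z_{i,j}=\big\{p:\ 2^{-i}\rho_{i,j}\leq\gamma_i(p)\leq2\rho_{i,j}\big\}.
\]
The \emph{weight} of an edge $e$ is $z_j(e)=\sum_{i=0}^Iz_{i,j}(e)$, where
\begin{equation}\label{eq:weights}
z_{0,j}(e)=\frac{\ell(e)}{\Delta}\,\ind{\ell(e)\geq\Delta/N}
\qquad\text{and}\qquad
z_{i,j}(e)=\frac{\Leb(e\cap Z_{i,j})}{\rho_{i,j}}\quad\text{for }1\leq i\leq I .
\end{equation}

\paragraph{Cuts.} The \emph{height} $H_j(v)$ of a vertex is the total weight of the edges between the root and $v$. Let $U$ be uniform on $[0,1)$. We cut the edge $(u,v)$ if
\[
\lfloor H_j(u)+U\rfloor\neq\lfloor H_j(v)+U\rfloor ,
\]
and we let $\cQ_j$ be the partition of the vertices into the connected components that remain. Two properties are immediate:
\begin{gather}
\P(e\text{ is cut at scale }j)=\min\big(1,z_j(e)\big),\label{eq:cutproba}\\
\text{a downward path contained in a block of $\cQ_j$ has total weight less than $1$.}\label{eq:light}
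\end{gather}

\begin{proof}[Proof of Theorem \ref{thm:decomposition}.\ref{it:finite}]
If $\Delta\leq\min_e\ell(e)$, then all the weights are at least $1$ and all the edges are cut. If $j$ is so large that $\Delta/N$ and all the $2^{-i}\rho_{i,j}$ exceed the total length of $T$, then all the weights vanish and no edge is cut.
\end{proof}

\subsection{Shape of the blocks - proof of Theorem \ref{thm:decomposition}.\ref{it:cover}}\label{sec:cover}

Let $C$ be a block of $\cQ_j$, and let $o$ be its vertex closest to the root. We write $\rho_i$ for $\rho_{i,j}$.

\begin{lemma}\label{lem:paths}
Let $P$ be a downward path contained in $C$.
\begin{enumerate}[$(a)$]
\item The length of $P$ is less than $2\Delta$.
\item If the first edge of $P$ is $i$-marked, then the length of $P$ is less than $2\rho_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ By \eqref{eq:weights} and \eqref{eq:light}, the edges of $P$ of length at least $\Delta/N$ have total length less than $\Delta$. There are fewer than $N$ other edges, so their total length is less than $\Delta$ too.

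$(b)$ Assume that $P$ has length at least $2\rho_i$, and let $P'$ be its initial portion of length exactly $2\rho_i$. Let $p\in P'$ be an interior point of an edge. Since $P$ begins with an $i$-marked edge, the marked edge that defines $\gamma_i(p)$ belongs to $P$, and $\gamma_i(p)\leq2\rho_i$. So if $p\notin Z_{i,j}$, then $p$ lies at distance less than $2^{-i}\rho_i$ below the upper end of an $i$-marked edge of $P$. By \eqref{eq:fewmarks}, such points cover a length less than $\rho_i$. Therefore $\Leb(P'\cap Z_{i,j})>\rho_i$, and the weight of $P$ is greater than $1$. This contradicts \eqref{eq:light}.
\end{proof}

By $(a)$, every vertex of $C$ is at distance less than $2\Delta$ from $o$, so $\diam C\leq4\Delta$. The next lemma says that $C$ is a thin neighbourhood of a small number of paths.

\begin{lemma}\label{lem:cover}
Let $1\leq i\leq I$ and $\varepsilon\geq\rho_i$. Then $C$ is covered by at most $2^{h_i}(2\Delta/\varepsilon+1)$ sets of diameter at most $5\varepsilon$.
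\end{lemma}

\begin{proof}
Let $C_i=\{v\in C: c_i(v)=c_i(o)\}$. This is a subtree rooted at $o$. Each $v\in C_i$ satisfies $g(v)<g(o)+h_i$, that is,
\[
n(v)>2^{-h_i}\,n(o).
\]
The vertices of $C_i$ that have no child in $C_i$ have pairwise disjoint sets of descendants in $T$, and all these descendants are descendants of $o$. There are thus fewer than $2^{h_i}$ such vertices, and $C_i$ is the union of fewer than $2^{h_i}$ downward paths starting from $o$.

We split each of these paths according to the value of $\lfloor d_T(o,\cdot)/\varepsilon\rfloor$. By Lemma \ref{lem:paths}$(a)$, this covers $C_i$ with at most $2^{h_i}(2\Delta/\varepsilon+1)$ pieces, each of diameter at most $\varepsilon$.

For $v\in C$, let $\pi(v)$ be the last vertex of $C_i$ on the path from $o$ to $v$. Either $\pi(v)=v$, or the path from $\pi(v)$ to $v$ begins with an $i$-marked edge. In both cases $d_T(v,\pi(v))\leq2\rho_i\leq2\varepsilon$, by Lemma \ref{lem:paths}$(b)$. The preimages of the pieces under $\pi$ cover $C$ and have diameter at most $5\varepsilon$.
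\end{proof}

\paragraph{Conclusion.} Let $1\leq k<2I$. We apply Lemma \ref{lem:cover} with $\varepsilon=2^{-k/2}\Delta$ and $i=\min(I,2I-k)$. This is allowed, because $i\geq1$ and
\[
\rho_i=2^{i/2-I}\Delta\leq2^{-k/2}\Delta .
\]
We have $h_i=2^{I-i}=\max(1,2^{k-I})$. The binary logarithm of the number of sets is therefore at most
\[
\big(1+2^{k-I}\big)+\log_2\big(2^{1+k/2}+1\big)\leq2^{k-I}+k/2+3=a_k .
\]
For $k=2I$ we cover $C$ by singletons, whose number is at most $N<2^\lambda\leq2^{a_{2I}}$.\qed

\subsection{Separation probabilities - proof of Theorem \ref{thm:decomposition}.\ref{it:stretch}}\label{sec:stretch}

Two vertices are separated by $\cQ_j$ only if an edge of the path between them is cut. By \eqref{eq:cutproba}, it is enough to prove that every edge $e$ satisfies
\begin{equation}\label{eq:goal}
\sum_{j\in\Z}2^j\min\big(1,z_{0,j}(e)\big)+\sum_{i=1}^I\sum_{j\in\Z}2^jz_{i,j}(e)\leq16\,\lambda\,\ell(e).
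\end{equation}

\paragraph{First sum.} The indices with $2^j\leq\ell(e)$ contribute at most $2\ell(e)$. There are at most $\lceil\log_2N\rceil\leq\lambda$ indices with $\ell(e)<2^j\leq N\ell(e)$, and each of them contributes $\ell(e)$. The other indices contribute nothing. The first sum is thus at most $(\lambda+2)\ell(e)\leq2\lambda\ell(e)$.

\paragraph{Second sum.} Fix $i$. The ratio $2^j/\rho_{i,j}=2^{-i/2}\lambda$ does not depend on $j$. A point $p$ belongs to $Z_{i,j}$ if and only if $\gamma_i(p)$ is finite and
\[
\gamma_i(p)/2\leq\rho_{i,j}\leq2^i\gamma_i(p).
\]
Since $\rho_{i,j}$ doubles when $j$ increases by one, this happens for at most $i+2$ values of $j$. Hence
\[
\sum_{j\in\Z}2^jz_{i,j}(e)=2^{-i/2}\lambda\int_e\big|\{j:p\in Z_{i,j}\}\big|\,dp\leq(i+2)\,2^{-i/2}\lambda\,\ell(e).
\]
With $x=2^{-1/2}$, we have $\sum_{i\geq1}(i+2)x^i=\frac{x}{(1-x)^2}+\frac{2x}{1-x}<14$. The second sum is therefore at most $14\lambda\ell(e)$. This proves \eqref{eq:goal}, and completes the proof of Theorem \ref{thm:decomposition}.\qed

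\subsection{Proof of Theorems \ref{thm:tree} and \ref{thm:product}}\label{sec:conclusion}

It suffices to prove Theorem \ref{thm:product}. The algorithm first draws the $(q,D)$-embedding. In Steps 1 and 2 we condition on it, and we equip $S$ with the metric $d_\varphi$.

We may assume that each $T_l$ has at most $2m$ vertices. To achieve this, keep only the subtree spanned by $\varphi_l(S)$, and suppress its vertices of degree two that are not in $\varphi_l(S)$. Let $\lambda=2^I$ be the smallest power of two which is greater than $\log_2(2m)$, so that
\begin{equation}\label{eq:lambda}
\lambda\leq2\log_2(2m).
\end{equation}
We apply Theorem \ref{thm:decomposition} to each $T_l$ with this value of $I$, and we call $\cQ_j^{(l)}$ the resulting partitions. Let $\cQ^\varphi_j$ be the partition of $S$ in which $x$ and $y$ are in the same block when, for every $l$, the vertices $\varphi_l(x)$ and $\varphi_l(y)$ are in the same block of $\cQ^{(l)}_j$.

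\paragraph{Step 1: the blocks are searchable.}

\begin{lemma}\label{lem:blocks}
Every block of $\cQ^\varphi_j$ is $\kappa2^j$-searchable for $d_\varphi$, with $\kappa=3125\,q^2$.
\end{lemma}

\begin{proof}
Let $C$ be such a block. We use Theorem \ref{thm:entropy} with $K=2I$,
\[
\delta_k=5q\,2^{j-k/2}\quad(0\leq k\leq K)\qquad\text{and}\qquad b_k=q\,a_k\quad(1\leq k\leq K+1).
\]
By Theorem \ref{thm:decomposition}.\ref{it:cover}, we have $\diam C\leq4q2^j\leq\delta_0$. For $1\leq k\leq K$, the product of the $q$ coverings gives a covering of $C$ by at most $2^{qa_k}\leq e^{b_k}$ sets of diameter at most $\delta_k$. For $k=K+1$, we use the singletons, whose number is at most $m\leq2^\lambda\leq e^{b_{K+1}}$.

Thus $C$ is $L$-searchable with $L=5q^22^j\,\Sigma^2$, where $\Sigma=\sum_{k=0}^{2I}2^{-k/4}\sqrt{a_{k+1}}$. By \eqref{eq:ak}, we have $a_{k+1}=2^{k+1-I}+(k+7)/2$, and so
\[
\Sigma\leq\sqrt2\sum_{k=0}^{2I}2^{-(2I-k)/4}+\sum_{k\geq0}2^{-k/4}\sqrt{\frac{k+7}{2}} .
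\]
Let $\sigma=\sum_{k\geq0}2^{-k/4}<6.3$. The first term is at most $\sqrt2\,\sigma<9$. The probability weights $2^{-k/4}/\sigma$ have mean $\sigma-1$, so by Jensen's inequality the second term is at most $\sigma\sqrt{(\sigma+6)/2}<16$. Hence $\Sigma\leq25$.
\end{proof}

\paragraph{Step 2: nested partitions.} Let $\cP_j$ be the common refinement of the $\cQ^\varphi_{j'}$ with $j'\geq j$. These partitions are nested. By Theorem \ref{thm:decomposition}.\ref{it:finite}, and because $d_\varphi$ separates the points of $S$, the partition $\cP_j$ consists of singletons for $j$ small and is $\{S\}$ for $j$ large. Each block of $\cP_j$ is contained in a block of $\cQ^\varphi_j$, so it is $\kappa2^j$-searchable.

Moreover, $\Sep_{\cP_j}\leq\sum_{j'\geq j}\Sep_{\cQ^\varphi_{j'}}$, and $\sum_{j\leq j'}2^j=2^{j'+1}$. Theorem \ref{thm:decomposition}.\ref{it:stretch} then gives, for all $x,y\in S$,
\begin{equation}\label{eq:nested}
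\sum_j2^j\,\E\,\Sep_{\cP_j}(x,y)
\leq2\sum_{l=1}^q\sum_{j'}2^{j'}\,\E\,\Sep_{\cQ^{(l)}_{j'}}\big(\varphi_l(x),\varphi_l(y)\big)
\leq32\,\lambda\,d_\varphi(x,y).
\end{equation}

\paragraph{Step 3: the algorithm.} The embedding and the partitions are drawn before the first request. When $r_t\in X$ arrives, we choose, by a deterministic rule, a site $r'_t$ that is closest to it for $d$. We submit $r'_t$ to the algorithm of Theorem \ref{thm:reduction}, run in $(S,d_\varphi)$ with the partitions $\cP_j$, and we assign $r_t$ to the site $s_t$ that it returns.

Let $(s^*_t)$ be an optimal assignment of the requests $(r_t)$. Since $d(r_t,r'_t)\leq d(r_t,s^*_t)$, we have
\[
\sum_td(r_t,r'_t)\leq\Opt\qquad\text{and}\qquad\sum_td(r'_t,s^*_t)\leq2\,\Opt .
\]
The points $r'_t$ and $s^*_t$ are not random. We use Theorem \ref{thm:reduction} conditionally on the embedding and the partitions, then \eqref{eq:nested} conditionally on the embedding, and finally we average over the embedding. This gives
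\[
\E\sum_td(r'_t,s_t)\leq\E\sum_td_\varphi(r'_t,s_t)
\leq128\,\kappa\lambda\sum_t\E\,d_\varphi(r'_t,s^*_t)
\leq256\,\kappa\lambda D\,\Opt .
\]
By the triangle inequality and \eqref{eq:lambda}, the competitive ratio is at most
\[
1+256\,\kappa\lambda D\leq2\cdot10^6\,Dq^2\log_2(2m).
\]
This proves Theorem \ref{thm:product}, and therefore Theorem \ref{thm:tree}.\qed

\begin{proof}[Proof of Corollary \ref{cor:classes}]
In case $(i)$, Theorem \ref{thm:embed} provides a $(1,D)$-embedding of $S$, with $D$ depending only on $k$.

In case $(ii)$, let $f$, $q$ and $\beta$ be as in Theorem \ref{thm:BDS}. We keep the finite subtrees spanned by the coordinates of $f(S)$, and we multiply their edge lengths by $\beta$. We add one more tree, namely a star with one leaf for each site and edges of length $\beta^2/2$. For distinct sites $x$ and $y$, the resulting metric is
\[
d_\varphi(x,y)=\beta\, d_1\big(f(x),f(y)\big)+\beta^2 .
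\]
Since $d(x,y)\geq1$, it lies between $d(x,y)$ and $3\beta^2d(x,y)$. We have obtained a $(q+1,3\beta^2)$-embedding of $S$.

In both cases we conclude with Theorem \ref{thm:product}.
\end{proof}

\subsection{The lower bound - proof of Proposition \ref{prop:lower}}\label{sec:lower}

Let $(x_1,\ldots,x_m)$ be a uniformly random ordering of the leaves. The first request is at the centre of the star, and the following ones are at $x_1,\ldots,x_{m-1}$. Then $\Opt=1$.

Just before $x_i$ is requested, $i$ servers have been used, and only $i-1$ leaves have been requested. So at least one of the $m-i+1$ other leaves has a used server. Given the past, $x_i$ is uniform among these leaves, and the expected cost of this request is at least $2/(m-i+1)$. The expected total cost of any algorithm is therefore at least
\[
1+\sum_{i=1}^{m-1}\frac{2}{m-i+1}=2\sum_{i=1}^m\frac1i-1 .
\]
The same lower bound then holds for at least one deterministic ordering of the leaves.\qed

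\appendix

\section{Useful theorems}\label{app}

\subsection{Kantorovich--Rubinstein duality}

This is the only external result needed for Theorems \ref{thm:tree} and \ref{thm:product}.

\begin{theorem}[{see \cite{Villani}}]\label{thm:KR}
For two probability measures $\nu$ and $\nu'$ on a finite metric space, $W(\nu,\nu')$ is the supremum of $\big|\int f\,d\nu-\int f\,d\nu'\big|$ over all $1$-Lipschitz functions $f$.
\end{theorem}

\subsection{Embeddings into trees and products of trees}

The two results below are used only in Corollary \ref{cor:classes}.

\begin{theorem}[\cite{CGNRS,LS}]\label{thm:embed}
For every $k$ there is a constant $D(k)$ with the following property. Let $G$ be a finite connected edge-weighted graph which is $k$-outerplanar or has pathwidth at most $k$. Then there are a random tree $T$ and a random map $\varphi:V(G)\to T$ such that, for all vertices $x$ and $y$,
\[
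d_T(\varphi(x),\varphi(y))\geq d_G(x,y)\ \text{ almost surely,}
\qquad
\E\,d_T(\varphi(x),\varphi(y))\leq D(k)\,d_G(x,y).
\]
\end{theorem}

\begin{theorem}[\cite{BDS}]\label{thm:BDS}
Let $(X,d)$ be a Gromov hyperbolic group with a word metric. There are an integer $q$, a constant $\beta\geq1$, and a map $f$ from $X$ to the product of $q$ copies of the infinite binary tree, such that for all $x,y\in X$,
\[
\beta^{-1}d(x,y)-\beta\leq d_1\big(f(x),f(y)\big)\leq\beta\,d(x,y)+\beta .
\]
Here $d_1$ is the sum of the distances in the $q$ factors.
\end{theorem}

\end{document}
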